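\documentclass{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\ex}{\mathbf e}
\newcommand{\nn}{\mathfrak n}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\Res}{Res}

\title{On the nondegenerate contact set of the biharmonic obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

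\begin{document}
\maketitle

\begin{abstract}
We study the biharmonic obstacle problem in $\R^n$ with a real-analytic obstacle, at the contact points where the Laplacian of the solution exceeds that of the obstacle. In every dimension, we prove that the contact set is an analytic hypersurface around $\HH^{n-1}$-almost every such point. In the plane, where Caffarelli and Friedman showed that this part of the contact set lies on $C^1$ curves, we prove that it is locally a finite union of points and analytic arcs. The main ingredient is a strong unique continuation theorem for the reaction of the obstacle. Its proof uses no monotonicity formula. It is based on a residue functional which is positive on the potential of every point load.
\end{abstract}
\noindent{\footnotesize\textbf{AMS-Subject Classification.} 35R35, 35J40, 35B60, 74K20.}

\tableofcontents

\section{Introduction}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded open set and let $\varphi$ be real-analytic in $\Omega$. In the obstacle problem for a plate, one minimizes $\int_\Omega|\Delta v|^2$ among the functions $v\ge\varphi$ with prescribed boundary data. If $v$ is the minimizer, then $u:=v-\varphi$ satisfies
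\begin{equation}\label{e:problem}
u\ge0,\qquad \mu:=\Delta^2u-f\ge0,\qquad \operatorname{supp}\mu\subset\Lambda:=\{u=0\},
\end{equation}
where $f=-\Delta^2\varphi$ is analytic. An analytic load can be absorbed in $f$. The measure $\mu$ is the reaction of the obstacle and $\Lambda$ is the contact set. Frehse \cite{Fr1,Fr2} proved that $u\in W^{3,2}_{loc}\cap C^{1,1}_{loc}$, and Caffarelli and Friedman \cite{CF} proved that $u\in C^2$ if $n=2$. By a \emph{solution} we mean a function with this regularity which satisfies \eqref{e:problem} for an analytic $f$.

Since $\Delta u$ is subharmonic up to a smooth term, it is defined at every point as the limit of its averages. This paper is about the \emph{nondegenerate contact set}
\[
\Lambda_+:=\{x\in\Lambda:\Delta u(x)>0\}.
\]
For $n=2$, Caffarelli and Friedman showed in 1979 that, near a point of $\Lambda_+$, the contact set is contained in a $C^1$ curve. We are not aware of any later result on the structure of $\Lambda_+$; see the survey \cite{DH}. In particular, the flatness theorem of Aleksanyan \cite{Ale} concerns points at which $\Delta u=0$.

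Knowing that $\Lambda$ lies on a curve does not tell which subset of the curve it is. For smooth obstacles every closed subset occurs: take $u=x_n^2+g(x')$, with $g\ge0$ smooth, and $f=\Delta^2u$. So the question is whether, over an analytic obstacle, the plate can touch down and lift off infinitely many times, or even along a Cantor set of positive measure.

For second order problems such questions have a long history. In the plane, finiteness was proved by Lewy \cite{Lewy} for the thin obstacle problem, by Sakai \cite{Sak} for the classical obstacle problem, and by De Philippis, Spolaor and Velichkov \cite{DSV} for Bernoulli problems. In higher dimension, Ferreri, Spolaor and Velichkov \cite{FSV} bounded the dimension of the set where a Bernoulli free boundary leaves an analytic wall. For the classical obstacle problem, Franceschini and Zato\'n \cite{FZ}, building on \cite{FRS}, covered the singular set by a $C^\infty$ hypersurface, up to a set of dimension $n-2$. These works rely on (quasi-)conformal maps or on Almgren's frequency, for which no counterpart is known in \eqref{e:problem}. For plates, Schild \cite{Sch} studied the coincidence set when the constraint acts on a prescribed thin set. In \eqref{e:problem}, the hypersurface which carries the reaction is itself unknown.

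We say that $x_0\in\Lambda_+$ is \emph{regular} if, near $x_0$, the set $\Lambda$ is an analytic hypersurface and $u$ is analytic up to it from each side. We denote by $\Sigma(u)$ the set of the remaining points of $\Lambda_+$. It is relatively closed in $\Lambda_+$. Our main result is the following.

\begin{theorem}[Structure of the nondegenerate contact set]\label{t:main}
Let $u$ be a solution of \eqref{e:problem} in $\Omega\subset\R^n$, with $f$ analytic. Then:
\begin{itemize}
\item[(i)] $\HH^{n-1}(\Sigma(u))=0$;
\item[(ii)] if $n=2$, then $\Sigma(u)$ has no accumulation point in $\Lambda_+$. Every $x_0\in\Lambda_+$ has a neighborhood in which $\Lambda\setminus\{x_0\}$ consists of at most two analytic arcs ending at $x_0$.
\end{itemize}
\end{theorem}

\begin{remark}
No sign condition on $f$ is required, while the example above shows that both claims fail for smooth $f$. The set $\Sigma(u)$ need not be empty. Adding $x_2^2$ to the $5/2$-homogeneous solution of \cite{Ale} gives, in polar coordinates, the solution
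\[
u=x_2^2+r^{5/2}\big(\cos\tfrac\alpha2-\tfrac15\cos\tfrac{5\alpha}2\big),\qquad f=0,
\]
whose contact set is a half-line. For its cylindrical extensions, $\Sigma(u)$ has dimension $n-2$. We do not know whether $\dim_{\HH}\Sigma(u)\le n-2$ always holds for $n\ge3$, and we make no claim about $\Lambda\setminus\Lambda_+$.
\end{remark}

The central step also gives the following result.

\begin{theorem}[Strong unique continuation]\label{t:square}
Let $u$ be a solution of \eqref{e:problem} near the origin. Suppose that $u-h^2$ vanishes to infinite order at $0$, for some $h\in C^\infty$ with $h(0)=0$ and $\nabla h(0)\neq0$. Then $\mu=0$ in a neighborhood of the origin, and the origin is a regular point.
\end{theorem}

\subsection{Main ideas and sketch of the proof}

\noindent\textbf{Step 1. Comparison with analytic solutions.} We compare $u$ with exact solutions which touch the obstacle along a whole analytic hypersurface. As in \cite{FSV}, these are produced by the Cauchy--Kovalevskaya theorem. Since no hypersurface is given in advance, they have to be corrected at every scale. We do this by linearization, in the spirit of the work of Savin and Yu \cite{SY} on singular points without monotonicity formulas.

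\medskip
\noindent\textbf{Step 2. Points of infinite order.} Suppose that the distance from $u$ to the analytic solutions decays faster than any power of the radius. We insert the point loads of $\mu$ gradually, from the outside towards the origin, and we follow the minimum of the resulting function on each vertical line. At the end of this process, all Taylor coefficients of the minimum vanish. On the other hand, we find a combination $\LL$ of these coefficients which every load changes in the same direction. This bounds high negative moments of $\mu$, and a De Giorgi-type iteration shows that $\mu=0$ near the origin.

As in \cite{FSV}, the nonlinear errors carry an extra power of a small quantity. This gain absorbs losses which are polynomial in the order of $\LL$, but not exponential ones. The main work is therefore to find integration contours on which no exponential factor is lost. We obtain them by convexifying the weight, as in Carleman estimates, and by tilting the contours according to the slope of the contact set.

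\medskip
\noindent\textbf{Step 3. Blow-up.} A density point of $\Sigma(u)$ would be a point of infinite order, which proves (i). In the plane we also treat the points of finite order, by counting the zeros and poles of a rational function attached to each blow-up.

\section{Analytic models and linearization}\label{s:models}
We write $x=(x',x_n)$, $\pi(x)=x'$, $\Pi=\{x_n=0\}$ and $q(x)=x_n^2/2$. Balls in $\R^n$, $\R^{n-1}$, $\C^n$, $\C^{n-1}$ are denoted by $B_r$, $B_r'$, $\BB_r$, $\BB_r'$. For complex vectors, $z^2=z\cdot z$ is the bilinear square. The rescalings
\[
u_{x_0,r}(x):=r^{-2}u(x_0+rx),\qquad u_r:=u_{0,r},
\]
are solutions with right-hand side $r^2f(x_0+rx)$. Our statements are local, so we fix $L$ and consider only solutions with $|D^2u|\le L$. Constants may depend on $n$ and $L$. We use two classical facts.
\begin{itemize}
\item[(F1)] A biharmonic function $w$ in $B_r$ extends holomorphically to $\BB_{r/2}$, where $|w|\le C\fint_{B_r}|w|$.
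\item[(F2)] (Cauchy--Kovalevskaya) Let $\psi$ be holomorphic in $\BB_r'$, with $\sup|\psi|/r$ small. Given bounded holomorphic data in $\BB_r$ and $\BB_r'$, the equation $\Delta^2w=f$, with $w,\dots,\partial_n^3w$ prescribed on the graph of $\psi$, has a unique solution in $\BB_{cr}$. It is bounded by $C_r$ times the supremum of the data.
\end{itemize}

\subsection{Models}
Fix a small dimensional constant $\eta_0$. If $V$ is holomorphic in $\BB_2$ and $|V-q|\le\eta_0$, then for $z'\in\BB'_{3/2}$ the equation $\partial_nV(z',z_n)=0$ has a unique solution $z_n=\psi(z')$ with $|z_n|\le1$. We call $\psi$, or its graph, the \emph{valley} of $V$. We use the same word for local solutions of this equation.

\begin{definition}[Models]
A \emph{model} is a pair of holomorphic solutions $U^\pm$ of $\Delta^2U^\pm=f$ in $\BB_2$, real at real points and with $|U^\pm-q|\le\eta_0$, which have the same valley $\psi$ and satisfy
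\[
U^+=U^-=0\quad\text{and}\quad\partial_n^2U^+=\partial_n^2U^-\qquad\text{on the valley.}
\]
The model is \emph{smooth} if $U^+=U^-$. Models on $B_r(x_0)$ are defined by rescaling, so they are holomorphic in $\BB_{2r}(x_0)$.
\end{definition}

We identify a model with the $C^2$ function $U$ on $B_1$ equal to $U^\pm$ where $\pm(x_n-\psi(x'))\ge0$. Let $\sigma$ be the lift of the measure $dx'$ to the graph of $\psi$. Then
\[
U\ge\tfrac14(x_n-\psi)^2,\qquad \Delta^2U=f+\theta\sigma,\qquad \theta:=(1+|\nabla\psi|^2)^2\,\partial_n^3(U^+-U^-)(x',\psi(x')).
\]

\subsection{Linearization}
A \emph{flat sequence} consists of solutions $u_j$ in $B_1$, models $U_j$ with the same right-hand sides, and numbers $\delta_j>0$, such that
\[
u_j\to q\ \text{ in }L^2(B_1),\qquad \theta_j\ge0\ \text{ in }B_1',\qquad \|u_j-U_j\|_{L^2(B_1)}\le\delta_j\to0.
\]
Then $u_j\to q$ uniformly, so the contact sets approach $\Pi$. By Vitali's theorem, $U_j^\pm\to q$ locally uniformly in $\BB_2$, so $\psi_j\to0$ and $\theta_j\to0$. We set $w_j:=(u_j-U_j)/\delta_j$.

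\begin{lemma}[Compactness]\label{l:compact}
For every $R<1$,
\begin{equation}\label{e:energy}
\|u_j-U_j\|^2_{W^{2,2}(B_R)}+\int_{B_R}U_j\,d\mu_j+\int_{B_R}u_j\theta_j\,d\sigma_j\le C_R\,\delta_j^2.
\end{equation}
Along a subsequence, $w_j\rightharpoonup w$ in $W^{2,2}_{loc}(B_1)$ and $u_j(x',\psi_j(x'))/\delta_j\to w(x',0)$ in $L^1_{loc}(B_1')$. Moreover, $\int\Delta w\,\Delta\zeta=0$ for every $\zeta\in C_c^\infty(B_1)$ which vanishes on $\Pi$.
\end{lemma}
\begin{proof}
We have $(u_j-U_j)\Delta^2(u_j-U_j)=-U_j\mu_j-u_j\theta_j\sigma_j$. Multiplying by the fourth power of a cutoff and integrating by parts gives \eqref{e:energy}, and the convergence claims follow. The function $\zeta_j(x)=\zeta(x',x_n-\psi_j(x'))$ vanishes on the valley and satisfies $\zeta_j^2\le CU_j$. Hence, for some $R<1$,
\[
\Big|\int\Delta w_j\,\Delta\zeta_j\Big|=\frac1{\delta_j}\Big|\int\zeta_j\,d\mu_j\Big|\le C\mu_j(B_R)^{1/2}.
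\]
This tends to zero, because $\mu_j=\Delta^2(u_j-U_j)+\theta_j\sigma_j\to0$ in distributions.
\end{proof}

Suppose that $w=0$ on $\Pi\cap B_r(p)$, where $p\in\Pi$ and $B_r(p)\subset B_1$. By the lemma, the odd part of $w$ with respect to $x_n$ is biharmonic. The even part is biharmonic in the upper half-ball and clamped on $\Pi$, so it extends across $\Pi$ by Duffin's reflection formula \cite{Duf}. Thus $w=W^\pm$ on $\{\pm x_n\ge0\}$, where $W^\pm$ are biharmonic in $B_r(p)$, holomorphic and bounded by $C_r$ in $\BB_{r/4}(p)$, and
\begin{equation}\label{e:W}
W^\pm=0,\qquad\partial_nW^+=\partial_nW^-,\qquad\partial_n^2W^+=\partial_n^2W^-\qquad\text{on }\Pi.
\end{equation}
In $B_r(p)$, the distribution $\Delta^2w$ is the measure on $\Pi$ with density $\vartheta:=\partial_n^3(W^+-W^-)$.

\begin{lemma}[Correction of the model]\label{l:correct}
There is $\rho=\rho(n)\in(0,1/8)$ such that, in this situation and for $j$ large, there are models $\tilde U_j$ on $B_{2\rho r}(p)$ with
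\[
\tilde U_j^\pm=U_j^\pm+\delta_jW^\pm+o(\delta_j)\ \text{ uniformly in }\BB_{4\rho r}(p),\qquad \|u_j-\tilde U_j\|_{L^2(B_{2\rho r}(p))}=o(\delta_j).
\]
If the $U_j$ are smooth, then $\tilde\theta_j/\delta_j\to\vartheta$. If in addition $\vartheta\equiv0$, then the $\tilde U_j$ are smooth.
\end{lemma}
\begin{proof}
Let $V^\pm=U_j^\pm+\delta_jW^\pm$. The valley of $V^+$ is within $C_r\delta_j$ of that of $U_j$, and it converges to $\Pi$. By \eqref{e:W}, and since $U_j^+-U_j^-\to0$, on this valley we have
\[
V^\pm=o(\delta_j),\qquad \partial_nV^-=o(\delta_j),\qquad \partial_n^2(V^--V^+)=o(\delta_j).
\]
Using (F2), subtract from $V^+$ and $V^-$ the biharmonic functions whose Cauchy data on this valley are $(V^+,0,0,0)$ and $(V^-,\partial_nV^-,\partial_n^2(V^--V^+),0)$, respectively. The result is a model $\tilde U_j$ with the stated expansion. The glued functions $(\tilde U_j-U_j)/\delta_j$ are bounded and converge to $w$ off $\Pi$, which gives the $L^2$ estimate. The last two claims follow from the construction, since $\vartheta\equiv0$ implies $W^+=W^-$.
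\end{proof}

The proof of the next result is postponed to Appendix \ref{a:eps}.

\begin{proposition}[$\eps$-regularity]\label{p:eps}
There is $\eps>0$ with the following property. Let $u$ be a solution in $B_1$, let $U$ be a model and let $0<\delta\le\eps$. If
\[
\|u-q\|_{L^2(B_1)}\le\eps,\qquad\|u-U\|_{L^2(B_1)}\le\delta,\qquad\theta\ge\delta/\eps\ \text{ in }B_1',
\]
then all points of $\Lambda\cap B_{1/8}$ are regular.
\end{proposition}

Applying it to $u_j$ and $\tilde U_j$ in a small fixed ball, we obtain:

\begin{corollary}\label{c:regular}
Consider a flat sequence with smooth models. If $w=0$ on $\Pi$ near $p$ and $\vartheta(p)>0$, then a fixed neighborhood of $p$ is disjoint from $\Sigma(u_j)$ for all large $j$.
\end{corollary}

\subsection{The excess}
Let $u$ be a solution with $u=q+o(|x|^2)$. For small $r$ we define
\[
\ex(r):=\inf\big\{\|u_r-U\|_{L^2(B_1)}:\ U\text{ is a smooth model with the same right-hand side as }u_r\big\}.
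\]
Let $U_*$ solve $\Delta^2U_*=f$ near $0$, with the Cauchy data of $q$ on $\Pi$. Its rescalings converge to $q$ locally uniformly in $\C^n$, so $\ex(r)\to0$. Almost optimal models converge to $q$ by Vitali's theorem, so they remain models after a fixed rescaling. Hence, for $t_0>0$ fixed and $r$ small,
\begin{equation}\label{e:excess}
\ex(tr)\le C_{t_0}\ex(r)\quad\text{for }t\in[t_0,1/2],\qquad\qquad \mu(B_{r/2})\le Cr^{n-2}\ex(r).
\end{equation}
The second bound follows by testing $\Delta^2(u_r-U)$ with a cutoff.

\section{Points of infinite order}\label{s:ucp}
We write $O(r^\infty)$ for a quantity which is $O(r^N)$ for every $N$. In this section we prove:

\begin{theorem}[Points of infinite order are regular]\label{t:ucp}
Suppose that $u=q+o(|x|^2)$ and $\ex(r)=O(r^\infty)$. Then $\mu=0$ near the origin, and the origin is a regular point.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:square}]
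We may assume that $h^2=q+O(|x|^3)$. Then $\Delta^2u=f$ in $\{|x_n|>|x'|\}$ near $0$, so $\Delta^2(h^2)-f$ vanishes to infinite order at $0$. Let $h_N$ be the Taylor polynomial of $h$ of degree $N$. The solution of $\Delta^2U=f$ with the Cauchy data of $h_N^2$ on $\{h_N=0\}$ satisfies $U-h^2=O(|x|^{N+2})$. Hence $\ex(r)=O(r^N)$, and Theorem \ref{t:ucp} applies.
\end{proof}

Write the fundamental solution of $\Delta^2$ as $\Phi(x)=\phi(x^2)$, where $\phi''(s)$ is a nonzero multiple of $s^{-n/2}$. Let $K(x,y)$ be $\Phi(x-y)$ minus its second order Taylor polynomial at $x=0$. Then $K$ is homogeneous of degree $4-n$, also for $n=2,4$, and
\begin{equation}\label{e:K}
\fint_{B_r}|K(x,y)|\,dx\le Cr^3|y|^{1-n}\qquad\text{for all }r>0,\ y\ne0.
\end{equation}
By \eqref{e:excess}, $\mu(B_r)=O(r^\infty)$. We replace $u$ by $u_r$, with $r$ small, and we restrict $\mu$ to $B_4$. The function
\[
A:=u-\int K(\cdot,y)\,d\mu(y)
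\]
solves $\Delta^2A=f$ in $B_4$, and $A=q+O(|x|^3)$ by \eqref{e:K}. Comparing $A$ with $U_*$ and using (F1), we see that $A\to q$ in $\BB_2$ as $r\to0$. So, given $N$, $\eps$ and $\ell_0$, we may assume that
\begin{equation}\label{e:small}
|A-q|\le\eps\ \text{ in }\BB_2,\qquad |y_n|\le\eps|y'|\ \text{ on }\Lambda\cap B_4,\qquad\int|y|^{-N}d\mu+\mu(B_4)\le\eps\ell_0^N.
\end{equation}
We call the points of $\Lambda\cap B_4\setminus\{0\}$ \emph{sources}, and we set $m(s):=\mu(\{|y'|\le s\})$. Theorem \ref{t:ucp} will follow by iterating the next estimate.

\begin{proposition}[From polynomial to exponential smallness]\label{p:step}
Let $N$ be large, then $\eps$ small, then $\ell_0$ small. Let $R\in[1/2,1]$ and $0<\ell\le\ell_0$, and suppose that
\begin{equation}\label{e:good}
m(R+\lambda)\le\eps\lambda^N\qquad\text{for all }\lambda\ge\ell.
\end{equation}
Then $m(R-\ell)\le e^{-1/\ell}$.
\end{proposition}

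We fix such $R$ and $\ell$, and an odd integer $k\in[\ell^{-3},2\ell^{-3}]$. In the proof, multiplicative constants may depend on $N$, while the constants in powers of $\eps$, $\ell$ and $k$ depend only on $n$. We use the following notation:
\[
\kappa\ \text{ is any quantity bounded by }C\eps^{c},\qquad \nn\ \text{ is any quantity bounded by }C\ell^{cN-C}.
\]
In particular, $k^C\nn$ is again of type $\nn$. We choose $N$ so that the finitely many quantities $\nn$ which occur are $O(\ell)$.

\subsection{Position of the sources}
A source is \emph{outer} if $|y'|>R+\ell$, and \emph{inner} otherwise. We split $\mu=\mu_{out}+\mu_{in}$ accordingly. By \eqref{e:small}, \eqref{e:good}, the Cauchy--Schwarz inequality and a dyadic summation,
\begin{equation}\label{e:moments}
\int|y|^{1-n}\,d\mu_{in}\le\nn,\qquad\int(|y'|-R)^{-N/2}\,d\mu_{out}\le\kappa.
\end{equation}
Let $V:=A+\int K(\cdot,y)\,d\mu_{out}$. Consider a path of bounded length in $\BB_{7/4}$, starting at $0$, on which
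\begin{equation}\label{e:away}
|(z-y)^2|\ge c\,(|y'|-R)^2\qquad\text{for all outer sources }y.
\end{equation}
By \eqref{e:moments}, $V$ continues analytically along it, with
\begin{equation}\label{e:V}
|D^j(V-q)|\le\kappa\qquad\text{for }j\le5.
\end{equation}
This applies in $\BB_{1/5}$, and in the complex $c\ell$-neighborhood of $\{|x'|\le R+3\ell/4,\ |x_n|\le1\}$. From now on, $\psi$ denotes the valley of $V$. It is holomorphic in $\BB'_{1/10}$ and in the complex $c\ell$-neighborhood of $B'_{R+\ell/2}$. There, its derivatives up to order $4$ are bounded by $\kappa$. Moreover, $\psi(0)=0$ and $\nabla\psi(0)=0$.

\begin{lemma}[The sources follow the valley]\label{l:position}
Let $y$ be a source.
\begin{itemize}
\item[(i)] If $|y'|\le R+\ell/2$, then $|y_n-\psi(y')|\le\nn|y'|$.
\item[(ii)] If $|y'|\ge R+\ell/2$ and $|x'|\le R$, then
\begin{equation}\label{e:S}
|y_n-\psi(x')-\nabla\psi(x')\cdot(y'-x')|\le\kappa|y'-x'|^2.
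\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
We use that $\nabla u(y)=0$, together with an interpolation inequality: if $|D^2w|\le C$ in $B_r(y)$ and $\fint_{B_r(y)}|w|\le\beta r^2$, with $\beta\le1$, then $|\nabla w(y)|\le Cr\beta^{1/(n+2)}$.

For (i), take $w=u-V$ and $r=\ell|y'|/8$. By \eqref{e:K} and \eqref{e:moments} we have $\beta\le\nn$. Hence $|\partial_nV(y)|\le\nn|y'|$, and the claim follows since $\partial_n^2V\ge1/2$.

For (ii), let $X=(x',\psi(x'))$ and $\lambda=|y-X|\ge\ell/2$. If $\lambda\ge1/4$, the claim follows from \eqref{e:small}. Otherwise, define $\tilde V$ as $V$, but using only the sources $\tilde y$ with $|\tilde y'|>R+4\lambda$. Then \eqref{e:V} holds for $\tilde V$ in $B_{2\lambda}(X)$. The omitted sources have mass at most $\eps(4\lambda)^N$. As above, this gives $\fint_{B_\lambda(y)}|u-\tilde V|\le\kappa\lambda^{N/2-n}$, and so $|\partial_n\tilde V(y)|\le\kappa\lambda^2$. By \eqref{e:moments}, the first and second derivatives of $V-\tilde V$ at $X$ are bounded by $\kappa\lambda^2$. Taylor's formula for $\partial_n\tilde V$ now yields
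\[
|\nabla\partial_nV(X)\cdot(y-X)|\le\kappa\lambda^2.
\]
Since $\nabla\partial_nV(X)=\partial_n^2V(X)\,(-\nabla\psi(x'),1)$, we first get $\lambda\le2|y'-x'|$ and then \eqref{e:S}.
\end{proof}

\subsection{Construction of the contours}
Let $0\le r\le R$, $|\alpha|\le\pi$ and $\omega\in S^{n-2}$. Write $p:=\nabla\psi(r\omega)=p_1\omega+p_\perp$, with $p_\perp\perp\omega$, and note that $|p|\le\kappa r$. We set
\begin{gather*}
\beta:=\frac{p_1}{1+|p_\perp|^2},\qquad b:=-\beta p_\perp,\qquad t(r,\alpha):=r\exp\Big(i\alpha-\frac r8(1-\cos\alpha)\Big),\\
z'(r,\alpha,\omega):=t(r,\alpha)\Big(\sqrt{1+|b|^2\sin^2\alpha}\ \omega+i\sin\alpha\ b\Big).
\end{gather*}
Then $(z')^2=t^2$. The tilt $b$, which vanishes if $n=2$, is chosen so that
\begin{equation}\label{e:tilt}
p\cdot(\omega+b)=\beta,\qquad b+\beta p=\beta p_1\omega.
\end{equation}
We say that a holomorphic germ at $0\in\C^{n-1}$ \emph{continues up to $r_1$} if it extends to a continuous family of germs at the points $z'(r,\alpha,\omega)$, $r\le r_1$.

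\begin{lemma}[The contours avoid the singularities]\label{l:contour}
The valley $\psi$ continues up to $R$, with $|\nabla\psi|+|D^2\psi|\le\kappa$. Let $Z=(z',\psi(z'))$, where $z'=z'(r,\alpha,\omega)$. If $y\in B_4$ satisfies $|y'|>r$ and \eqref{e:S} with $x'=r\omega$, then
\begin{equation}\label{e:lower}
|(Z-y)^2|\ge c\,(|y'|-r)^2.
\end{equation}
\end{lemma}
\begin{proof}
It suffices to prove \eqref{e:lower} assuming that $\psi$ continues up to $r$ with $|D^2\psi|\le\kappa_0$, for a small dimensional constant $\kappa_0$. Indeed, Lemma \ref{l:position}(ii) and \eqref{e:lower} then give \eqref{e:away}, and hence \eqref{e:V}. By the implicit function theorem, $\psi$ continues a little further, with the better bound $\kappa$. The lemma then follows by continuity in $r$.

Set $Q=(Z-y)^2$, $d=|y'|-r$, $\eta=y'-r\omega$ and $\xi=z'-r\omega$. Taylor's formula along the curve $\alpha\mapsto z'$ and \eqref{e:S} give
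\begin{equation}\label{e:height}
\psi(z')-y_n=p\cdot(\xi-\eta)+O\big(\kappa_0(r^2\alpha^2+|\eta|^2)\big).
\end{equation}
We also have $|y'|-|t|\ge d+cr^2\alpha^2$ and $d\le|\eta|$. We distinguish three cases.

\emph{Case 1: $|\alpha|\ge1$.} Then $|y'|-|t|\ge c|y'|^2$. The claim follows from
\[
|(t\omega-y')^2|\ge(|y'|-|t|)^2,\qquad |Q-(t\omega-y')^2|\le C\kappa_0|y'|^4.
\]

\emph{Case 2: $|\alpha|\le1$ and $|\eta|\ge20r|\alpha|$.} Then $|\xi|\le|\eta|/10$ and $|\psi(z')-y_n|\le C\kappa_0|\eta|$. Hence $|Q|\ge|\eta|^2/2\ge d^2/2$.

\emph{Case 3: $|\alpha|\le1$ and $|\eta|\le20r|\alpha|$.} We have $\xi=ir\alpha(\omega+b)+O(r\alpha^2)$. By \eqref{e:tilt} and \eqref{e:height},
\begin{align*}
\im\big(e^{-i\alpha}(z'-y')^2\big)&=-(|y'|^2-|t|^2)\sin\alpha-2|t|\sin\alpha\ b\cdot\eta,\\
\im\big(e^{-i\alpha}(\psi(z')-y_n)^2\big)&=-2r\alpha\beta\,p\cdot\eta+O(\kappa_0r^4|\alpha|^3).
\end{align*}
Adding these and using \eqref{e:tilt} again, we get
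\[
\im(e^{-i\alpha}Q)=-(|y'|^2-|t|^2)\sin\alpha-2r\alpha\beta p_1\,\omega\cdot\eta+O(\kappa_0r^4|\alpha|^3).
\]
The first term has modulus at least $cr|\alpha|(d+r^2\alpha^2)$. It dominates the others, because $|\beta p_1|\le\kappa r^2$ and $|\omega\cdot\eta|\le d+|\eta|^2/(2r)\le d+Cr\alpha^2$. Hence $|Q|\ge cr|\alpha|d\ge cd^2$.
\end{proof}

\subsection{A positive functional}
For a holomorphic germ $G$ at $0\in\C^{n-1}$ we define
\[
\bar G(t):=\fint_{S^{n-2}}G(t\omega)\,d\omega,\qquad P(t):=t^{-k}e^{kt/2},\qquad\LL(G):=\Res_{t=0}\ \frac{P(t)\,\bar G'''(t)}{t}.
\]
The number $\LL(G)$ depends on finitely many Taylor coefficients of $G$.

Suppose that $G$ continues up to $r_1$. The volume form of $S^{n-2}$ extends to a holomorphic form of top degree on the quadric $\{\zeta^2=1\}$. The map $\omega\mapsto z'/t$ is a cycle in this quadric which depends smoothly on $(r,\alpha)$. By Stokes' theorem, the integral of $G(t\zeta)$ over this cycle can be computed, locally in $t$, with the cycle frozen. This integral therefore extends $\bar G$ holomorphically to the region enclosed by the curve $t(r_1,\cdot)$, and $|\bar G|\le C\sup|G|$ there. Since $\re t(r,\alpha)\le r-\frac r2(1-\cos\alpha)$, we have
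\begin{equation}\label{e:weight}
|P(t(r,\alpha))|\le P(r)\,e^{-kr(1-\cos\alpha)/8}.
\end{equation}
Integrating by parts three times along the curve, we conclude that
\begin{equation}\label{e:upper}
|\LL(G)|\le Ck^3r_1^{-3}P(r_1)\sup|G|,
\end{equation}
where the supremum is taken over the contours with $r\le r_1$.

\begin{lemma}[Positivity]\label{l:positive}
There is a sign $\varsigma=\pm1$, depending only on $n$, with the following property. Let $0<a:=|y'|\le R$, let $\bar y=(y',\psi(y'))$, and let $G(z')=K\big((z',\psi(z')),\bar y\big)$. Then
\[
\varsigma\LL(G)\ge c\,a^{1-n}P(a).
\]
\end{lemma}
\begin{proof}
Set $\omega_0=y'/a$, $\psi_a(z')=\psi(az')/a$ and $F(t)=a^{n-4}\bar G(at)$. Then $\LL(G)=a^{1-n}P(a)I(F)$, where
\[
I(F):=\Res_{t=0}\ t^{-k-1}e^{ka(t-1)/2}F'''(t).
\]

\emph{Step 1: the flat case.} Let $F_0$ be defined as $F$, with $\psi$ replaced by $0$. Pizzetti's formula for spherical means in $\R^{n-1}$ gives
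\[
F_0(t)=c_n\sum_{j\ge2}\frac{\Gamma(j+\frac n2-2)\,\Gamma(j-\frac12)}{\Gamma(j+\frac{n-1}2)\,j!}\,t^{2j},\qquad c_n\neq0.
\]
Let $\varsigma$ be the sign of $c_n$. The fractions are comparable to $j^{-3}$. So $\varsigma F_0'''$ is odd, and its odd Taylor coefficients lie between two positive constants. As $k$ is odd and $a\le1$,
\[
\varsigma I(F_0)\ge c\,e^{-ka/2}\sum_{j<k,\ j\text{ even}}\frac{(ka/2)^j}{j!}\ge c.
\]
It remains to show that $I(F-F_0)$ is small.

\emph{Step 2: continuation beyond the unit circle.} If $a\le1/100$, let $h=1/10$ and $\alpha_*=\pi$. Otherwise, let $h=\alpha_*=c\ell$, with $c$ small. Put $\Theta(\gamma)=\min\{\gamma,\pi-\gamma,h\}$ and
\[
\mathcal E:=\big\{t=e^{\lambda+i\alpha}:\ 0\le\alpha\le\alpha_*,\ -h\le\lambda\le\Theta(\alpha)/2\big\}\setminus\{\pm1\}.
\]
In the integral defining $F$, write $\omega=\omega_0\cos\gamma+\omega_\perp\sin\gamma$, with $\gamma\in[0,\pi]$, and replace $\gamma$ by $\gamma-i\Theta(\gamma)$. If $n=2$, then $\gamma\in\{0,\pi\}$ and nothing changes. For $t\in\mathcal E$, the points $t\omega$ and $\omega_0$ lie in a convex set where $\psi_a$ is holomorphic, with derivatives up to order $3$ bounded by $\kappa$. We have
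\[
Q_0:=(t\omega-\omega_0)^2=\big(t-e^{\Theta(\gamma)+i\gamma}\big)\big(t-e^{-\Theta(\gamma)-i\gamma}\big).
\]
Let $d:=\min\{|t-1|+\gamma,\ |t+1|+\pi-\gamma\}$, so that $|t\omega-\omega_0|\le Cd$. Both factors of $Q_0$ have modulus at least $cd$. For the first one, this follows from $2(\Theta(\gamma)-\lambda)\ge\Theta(\gamma)-|\alpha-\gamma|$ and from the choice of $\alpha_*$. For the second one, it follows from $\alpha,\gamma\in[0,\pi]$.

Let $Q=Q_0+(\psi_a(t\omega)-\psi_a(\omega_0))^2$. Then
\[
|\partial_t^jQ_0|\le Cd^{2-j}\ \text{ and }\ |\partial_t^j(Q-Q_0)|\le\kappa d^{2-j}\ \text{ for }j\le2,\qquad|\partial_t^3Q|\le\kappa.
\]
In particular $Q\ne0$, so the deformed integral is holomorphic near $\mathcal E$. For real $t\in[e^{-h},1)$, the same bounds hold throughout the deformation, so the integral agrees with $F$ by Cauchy's theorem. The bounds also give
\[
|\partial_t^3(\phi(Q)-\phi(Q_0))|\le\kappa d^{1-n}.
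\]
The polynomial part of $K$ contributes at most $\kappa$ to the third derivative. Integrating against $\sin^{n-3}\gamma\,d\gamma$, or summing two terms if $n=2$, we obtain
\begin{equation}\label{e:F}
|F'''(t)-F_0'''(t)|\le\frac{\kappa}{|t^2-1|}
\end{equation}
in $\mathcal E$ and, by symmetry, in its complex conjugate.

\emph{Step 3: conclusion.} We compute $I(F-F_0)$ on a closed curve containing the arc
\[
\lambda=\Theta(|\alpha|)/2-1/k,\qquad|\alpha|\le\alpha_*.
\]
On this arc, $|t^{-k}e^{ka(t-1)/2}|\le Ce^{-k\Theta(|\alpha|)/5}$ and $|t^2-1|\ge c/k$. By \eqref{e:F}, the arc contributes at most $\kappa$. If $a\le1/100$, the arc is closed. Since the undeformed integral shows that $F$ is holomorphic for $|t|<e^{-h/2}$, we are done in this case.

Let $a>1/100$. The point $\bar y$ satisfies \eqref{e:S}, by Taylor's formula. By Lemma \ref{l:contour}, $G$ continues up to $a(1-1/k)$, with $|G|\le k^C$. We close the arc by two radial segments at $|\alpha|=h$ and by the curve $t(r,\alpha)/a$, $|\alpha|\ge h$, where $r=a(1-2/k)$. On these pieces, $|F'''-F_0'''|\le k^C$, by \eqref{e:F} and Cauchy's estimates. By \eqref{e:weight}, the weight $|t^{-k}e^{ka(t-1)/2}|$ is at most $Ce^{-ckh^2}$ on the curve, and it decreases outwards along the segments. These pieces therefore contribute at most $k^Ce^{-c/\ell}$, which is small if $\ell_0$ is small.
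\end{proof}

\subsection{Inserting the sources: proof of Proposition \ref{p:step}}
Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. For $0<s\le R$ we set $\chi_s(y):=\chi(k(|y'|/s-1))$ and
\[
u^s:=A+\int\chi_s(y)K(\cdot,y)\,d\mu=V+\int\chi_s(y)K(\cdot,y)\,d\mu_{in}.
\]
Near the origin, $u^s$ is holomorphic and $u^s=q+O(|z|^3)$. Let $\psi_s$ be the germ of its valley, and let $g_s(z'):=u^s(z',\psi_s(z'))$.

\emph{Step 1: the limit $s\to0$.} By \eqref{e:K}, $\fint_{B_s}|u-u^s|=O(s^\infty)$. Since $\ex(s)=O(s^\infty)$, there are smooth models $U$ on $B_s$ with $\fint_{B_s}|u^s-U|=O(s^\infty)$. This difference is biharmonic in $B_{s/2}$, so it is $O(s^\infty)$ in $\BB_{s/4}$, by (F1). As $U$ vanishes on its valley, $g_s=O(s^\infty)$ in $\BB'_{s/8}$. Therefore
\begin{equation}\label{e:limit}
\text{every Taylor coefficient of $g_s$ at $0$ tends to zero as }s\to0.
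\end{equation}

\emph{Step 2: continuation of $g_s$.} Let $Z$ be as in Lemma \ref{l:contour}, with $r\le s(1-2/k)$, and let $y$ be a source with $\chi_s(y)\neq0$. Then $|y'|-r\ge c|y|/k$. We claim that
\[
|(z-y)^2|\ge c|y|^2k^{-2}\qquad\text{whenever }|z-Z|\le csk^{-2}.
\]
It is enough to check this at $z=Z$. If $|y'|\ge R+\ell/2$, we apply \eqref{e:lower} to $y$. Otherwise, we apply it to $\bar y=(y',\psi(y'))$ and use Lemma \ref{l:position}(i).

For such $z$ we get $|K(z,y)|\le k^Cs^3|y|^{1-n}$, and so $|u^s-V|\le\nn s^3$ by \eqref{e:moments}. Moreover, \eqref{e:away} and \eqref{e:V} hold at $z$. By Rouch\'e's theorem in the variable $z_n$, the germs $\psi_s$ and $g_s$ continue up to $s(1-2/k)$, with
\[
|\psi_s-\psi|\le\nn s,\qquad|g_s|\le C.
\]

\emph{Step 3: monotonicity of $\LL(g_s)$.} Since $\partial_nu^s=0$ on the valley of $u^s$,
\[
\partial_sg_s=\int\partial_s\chi_s(y)\,G_{s,y}\,d\mu(y),\qquad G_{s,y}(z'):=K\big((z',\psi_s(z')),y\big).
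\]
Here $\partial_s\chi_s\le0$, and only the sources with $s(1-1/k)\le|y'|\le s$ contribute. For such a source, let $G$ be as in Lemma \ref{l:positive}. By Step 2 and Lemma \ref{l:position}(i), $|G_{s,y}-G|\le\nn s^{4-n}$ on the contours with $r\le s(1-2/k)$. Since $P(s(1-2/k))\le CP(|y'|)$, the bound \eqref{e:upper} and Lemma \ref{l:positive} give
\[
\varsigma\LL(G_{s,y})\ge(c-\nn)|y'|^{1-n}P(|y'|)\ge cP(|y'|).
\]
Integrating from $s$ to $R$, we find
\[
\varsigma\LL(g_s)-\varsigma\LL(g_R)\ge c\int(\chi_s-\chi_R)\,P(|y'|)\,d\mu.
\]
We let $s\to0$, using \eqref{e:limit}, and we estimate $\LL(g_R)$ by \eqref{e:upper}. The result is
\[
\int_{\{|y'|\le R-\ell\}}P(|y'|)\,d\mu\le Ck^3P(R).
\]
Since $(\log P)'\le-k/2$ on $(0,1]$, we conclude that $m(R-\ell)\le Ck^3e^{-k\ell/2}\le e^{-1/\ell}$.\qed

\subsection{Iteration: proof of Theorem \ref{t:ucp}}
We may assume that $\ell_0<1/8$ and that $e^{-1/\ell}\le\eps(\ell/2)^N$ for all $\ell\le\ell_0$. By \eqref{e:small}, the pair $(1,\ell_0)$ satisfies \eqref{e:good}. If $(R,\ell)$ satisfies \eqref{e:good}, then so does $(R-2\ell,\ell/2)$. This is clear for $\lambda\ge\ell$, and it follows from Proposition \ref{p:step} for $\ell/2\le\lambda\le\ell$. Iterating, we get $m(1-4\ell_0)=0$.

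Thus $u$ is analytic near the origin, and $u^s=u$ for $s\le1/2$. By \eqref{e:limit}, $u$ vanishes on its valley. Since $\partial_n^2u>0$ near the origin, $\Lambda$ coincides there with the valley.\qed

\section{Blow-up and proof of Theorem \ref{t:main}}

\subsection{Density points: proof of (i)}
Since $D^2u\in W^{1,2}_{loc}$, $\HH^{n-1}$-almost every point is a Lebesgue point of $D^2u$. At such a point $x\in\Lambda_+$, the rescalings $u_{x,r}$ converge to a nonzero nonnegative quadratic form. All tangent directions to $\Lambda$ at $x$ lie in its kernel. Hence $\Lambda_+$ is countably $(n-1)$-rectifiable (see \cite[Chapter 15]{Mat}).

Suppose that $\HH^{n-1}(\Sigma(u))>0$. Then $\Sigma(u)$ meets some $C^1$ hypersurface in a set of positive measure. Choose a density point of this set which is also a Lebesgue point of $D^2u$. After a rigid motion and a multiplication by a constant, we have $0\in\Sigma(u)$, $u=q+o(|x|^2)$ and
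\begin{equation}\label{e:density}
\HH^{n-1}\big(B_1'\setminus\pi(\Sigma(u_r)\cap B_1)\big)\to0\qquad\text{as }r\to0.
\end{equation}
By Theorem \ref{t:ucp} and \eqref{e:excess}, $\ex(r)>0$ for small $r$. Take any sequence $r_j\to0$. Then $u_j=u_{r_j}$ and $\delta_j=2\ex(r_j)$, together with suitable smooth models $U_j$, form a flat sequence. Let $w$ be a limit given by Lemma \ref{l:compact}.

We claim that $w=0$ on $\Pi$. Fix $R<1$ and set
\[
M_j(x'):=\sup\big\{|\partial_nw_j(x',x_n)|^2:\ |x_n|\le(1-R)/2\big\}.
\]
By \eqref{e:energy} and the one-dimensional Sobolev inequality, $\int_{B_R'}M_j\le C_R$. Let $x\in B_1$ be a contact point of $u_j$, with $x'\in B_R'$ and $j$ large. Since $\partial_nu_j(x)=0$,
\[
|x_n-\psi_j(x')|\le2|\partial_nU_j(x)|=2\delta_j|\partial_nw_j(x)|.
\]
As $|D^2u_j|\le L$, it follows that $u_j(x',\psi_j(x'))\le C\delta_j^2M_j(x')$. Together with \eqref{e:density} and Lemma \ref{l:compact}, this proves the claim.

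The density $\vartheta$ of $\Delta^2w=\lim\mu_j/\delta_j$ is nonnegative. By Corollary \ref{c:regular} and \eqref{e:density}, it is nowhere positive. Lemma \ref{l:correct} then gives $\ex(2\rho r_j)=o(\ex(r_j))$ along a subsequence. The sequence $r_j$ was arbitrary, so $\ex(2\rho r)=o(\ex(r))$ as $r\to0$, and hence $\ex(r)=O(r^\infty)$. By Theorem \ref{t:ucp}, the origin is regular, which is a contradiction.\qed

\subsection{Global profiles in the plane}
Now let $n=2$. A \emph{profile of growth $\lambda$} consists of a function $G\in C^1(\R)$, a measure $\nu$ on $\R$, and a holomorphic function $H$ in the upper half-plane, such that $(G,\nu)\neq(0,0)$ and
\begin{gather*}
G\ge0,\qquad G(0)=0,\qquad\nu\ge0,\qquad\operatorname{supp}\nu\subset\{G=0\},\\
|H(z)|\le C\frac{(1+|z|)^{\lambda-2}}{\im z},\qquad H(\cdot+i0)=G'''-\tfrac i4\nu\quad\text{in distributions.}
\end{gather*}
By the reflection principle, near any real point we have $H=F'''$ and $G=\re F$, where
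\begin{equation}\label{e:rep}
F(z)=\frac1{8\pi}\int(z-t)^2\log(z-t)\,\zeta(t)\,d\nu(t)+F_1(z).
\end{equation}
Here $\zeta$ is a cutoff, and $F_1$ is holomorphic across $\R$ and real on $\R$. We set
\[
S(\tau):=\max_{[-\tau,\tau]}G+\tau^2\nu([-\tau,\tau]).
\]
The next proof combines Lewy's reflection argument \cite{Lewy} with the counting of negative squares of Krein and Langer \cite{KL}.

\begin{lemma}[Profiles]\label{l:profile}
Consider a profile of growth $\lambda=2m+7/2$, where $m\ge0$ is an integer. Then $S(\tau)\ge c\tau^{\lambda-1/2}$ for small $\tau$, with $c>0$ depending on the profile. Moreover, at least one of the following holds:
\begin{itemize}
\item[(a)] $m\ge1$ and $S(\tau)\ge c\tau^{\lambda-5/2}$ for small $\tau$;
\item[(b)] $\{G=0\}$ is connected, and $\nu$ has a positive analytic density at its interior points other than $0$.
\end{itemize}
\end{lemma}
\begin{proof}
If $H\equiv0$, then $G=ct^2$ and the claims hold. So let $H\not\equiv0$. We call the components of $\{G>0\}$ \emph{gaps}. Across a gap, $H$ is holomorphic and equal to $G'''$.

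\emph{Step 1: there are finitely many gaps.} At the endpoints of a bounded gap, $G=G'=0$. So $G''$ takes the signs $+,-,+$ in this order, and $H$ changes sign from $-$ to $+$ at some point of the gap. Near this point, $H=i\delta$ has a solution in the upper half-plane for all small $\delta>0$. It is thus enough to bound the number of such solutions $z_1,\dots,z_J$.

By Liouville's theorem, there are an integer $M$ and a real polynomial $p$ such that
\[
H(z)=p(z)+\frac1{4\pi}\int\frac{(1+z^2)^M}{(1+t^2)^M}\,\frac{d\nu(t)}{z-t}.
\]
The integrand differs from $1/(z-t)$ by a real polynomial in $z$ of degree less than $2M$. Hence, if $\sum_jc_jz_j^l=0$ for all $0\le l\le\max\{2M,\deg p\}$, then
\[
\sum_{j,j'}c_j\bar c_{j'}\frac{2i\delta}{z_j-\bar z_{j'}}=\sum_{j,j'}c_j\bar c_{j'}\frac{H(z_j)-\overline{H(z_{j'})}}{z_j-\bar z_{j'}}=-\frac1{4\pi}\int\Big|\sum_j\frac{c_j}{z_j-t}\Big|^2d\nu\le0.
\]
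The form on the left is positive definite. Therefore $J\le\max\{2M,\deg p\}+1$.

\emph{Step 2: $H^2$ is rational.} The function $H$ is real on the gaps and imaginary in the interior of $\{G=0\}$. So $H^2$ extends by reflection to the complement of a finite subset of $\R$, and the growth bound implies that it is rational. The measure $\nu$ has no atoms. Indeed, by \eqref{e:rep}, the second difference quotients of $G$ would tend to $-\infty$ at an atom, which is a minimum point of $G$. Consequently, the poles of $H^2$ are simple, and each of them separates a gap from an interval on which $G=0$. In particular, $G\in C^2$, and $G''=0$ at the poles. By Rolle's theorem, a bounded gap with $j$ poles among its endpoints contains at least $1+j$ zeros of $H$.

\emph{Step 3: counting.} Let $o(z)$ be the order of $H^2$ at $z$, and let $D=\sum_{z\in\C}o(z)$. Let $s_0$ be the number of gaps with endpoint $0$, and let $s_\infty$ be the number of unbounded gaps. Set
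\[
i_0:=o(0)+s_0\ge0,\qquad i_\infty:=D+s_\infty.
\]
To each gap we assign the sum of the orders at its interior points, minus $1$ for each endpoint which is a pole or the origin, plus $1$ if the gap is unbounded. The difference $i_\infty-i_0$ is the sum of these numbers and of the orders of the remaining zeros of $H^2$ other than $0$. By Step 2, a bounded gap gets a positive number, and an unbounded gap gets a nonnegative one. Thus $i_0\le i_\infty$, and equality implies (b).

At infinity, $H\sim cz^{D/2}$. The conditions $G\ge0$ and $\nu\ge0$ restrict $D$ as follows.
\begin{itemize}
\item If $s_\infty=0$, the density of $\nu$ behaves like $t^{D/2}$, so $D/2$ is even.
\item If $s_\infty=1$, then $D$ is odd. Comparing the signs of $G$ and $\nu$ on the two sides gives $\sin(\pi D/2)<0$.
\item If $s_\infty=2$, then either $D=-2$, or $G$ behaves like $t^{3+D/2}$ and $D/2$ is odd.
\end{itemize}
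In all cases, $4$ divides $i_\infty$. Since $D\le2\lambda-6=4m+1$, we get $i_\infty\le4m$.

If $G''(0)>0$, then $i_0\ge2$, so $m\ge1$. Since $S(\tau)\ge c\tau^2$, the first claim and (a) hold. If $G''(0)=0$, the same sign considerations at the origin show that $4$ divides $i_0$. Moreover, $S(\tau)\ge c\tau^{3+o(0)/2}\ge c\tau^{3+i_0/2}$, which gives the first claim. If $i_0\le4m-4$, we get (a). Otherwise $i_0=i_\infty$, and we get (b).
\end{proof}

\subsection{Points of finite order: proof of (ii)}
Suppose that $0\in\Lambda_+$ is an accumulation point of $\Sigma(u)$, so that $0\in\Sigma(u)$. As $u\in C^2$, the matrix $D^2u(0)$ has rank one, and we may assume that $u=q+o(|x|^2)$. For a small fixed $c_0$, let
\[
g(t):=\min_{|x_2|\le c_0}u(t,x_2).
\]
Near the origin, $\Lambda=\Lambda_+$ is the part of the $C^1$ graph $\{\partial_2u=0\}$ which lies over $\{g=0\}$.

For large $j$, set $E_j:=4^{-j}\ex(2^{-j})$. By \eqref{e:excess} and Theorem \ref{t:ucp}, we have $0<E_{j+1}\le CE_j$, and there is a smallest $\lambda\in\{7/2,11/2,\dots\}$ such that $2^{\lambda j}E_j$ is unbounded.

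\emph{Step 1: blow-ups.} Let $j\to\infty$ along a sequence for which, for some $\lambda'\ge7/2$,
\begin{equation}\label{e:growth}
\limsup_j\,E_{j-i}/E_j\le C2^{\lambda'i}\qquad\text{for every }i\ge0.
\end{equation}
For each $i$, apply Lemma \ref{l:compact} at the scales $2^{i-j}$, with almost optimal smooth models. The convergence $w_j\to w$ is locally uniform, since $n=2$. Hence, along a diagonal subsequence,
\[
g(2^{-j}t)/E_j\to G(t)\ \text{ locally uniformly},\qquad 4^{-j}\mu(2^{-j}\,\cdot\,)/E_j\rightharpoonup\nu.
\]
Here $\nu$ lives on $\{G=0\}\subset\Pi=\R$. At each scale, and up to normalization, $G$ is the trace of $w$ and $\nu=\Delta^2w$. Subtracting from $w$ the potential of $\zeta\nu$ and using (F1), we obtain \eqref{e:rep}, with $|F'''|\le C/\im z$ for $|z|<1/8$. The functions $F'''$ from different scales patch together, because they are determined by their boundary values. By \eqref{e:growth}, they define a function $H$ of growth $\lambda'$.

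If $G$ and $\nu$ both vanished, Lemma \ref{l:correct} would give $E_j=o(E_{j-i})$ for a fixed $i$, against \eqref{e:growth}. So we have obtained a profile of growth $\lambda'$. Finally, \eqref{e:energy} and \eqref{e:excess} at the scales $2^{-j-i}$ give
\begin{equation}\label{e:below}
\liminf_j\,E_{j+i}/E_j\ge c\,S(2^{-i-2})\qquad\text{for every }i\ge0.
\end{equation}

\emph{Step 2: every sequence satisfies \eqref{e:growth} with $\lambda'=\lambda$.} Let $a_j=2^{\lambda j}E_j$. Call $j$ a \emph{record} if $a_j$ is larger than all previous terms. There are infinitely many records, and \eqref{e:growth} holds along any sequence of them. By Lemma \ref{l:profile} and \eqref{e:below}, such a sequence has a subsequence on which $a_{j+i}>a_j$ for a fixed $i$. Hence the distance between consecutive records is bounded. Comparing an arbitrary index with the next record, and using $E_{j+1}\le CE_j$, we get the claim.

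\emph{Step 3: every blow-up satisfies (b).} Suppose that (a) holds for the blow-up along a sequence $j_l$. Then $\lambda-2\ge7/2$, and $b_j:=2^{(\lambda-2)j}E_j$ is bounded, by the minimality of $\lambda$. By \eqref{e:below}, $\liminf_lb_{j_l+i}/b_{j_l}\ge c2^{i/2}$ for large $i$. Choose $j_l'\ge j_l$ with
\[
b_{j_l'}\ge\tfrac12\sup_{j\ge j_l}b_j.
\]
Then $b_{j_l'}/b_{j_l}\to\infty$, so $j_l'-j_l\to\infty$. Therefore \eqref{e:growth} holds along $j_l'$, with $\lambda'=\lambda-2$. The first claim of Lemma \ref{l:profile} and \eqref{e:below} now give $b_{j_l'+i}>2b_{j_l'}$ for some $i$ and $l$. This contradicts the choice of $j_l'$.

\emph{Step 4: conclusion.} Up to a reflection, there are points of $\Sigma(u)$ converging to the origin with first coordinates $t_l>0$. We blow up at dyadic scales $r_l$ such that $t_l/r_l\to a\in[1/4,1/2]$. Then $G(a)=0$. By (b) and Corollary \ref{c:regular}, $a$ is not an interior point of $\{G=0\}$. Hence $G>0$ on $(a,\infty)$, and so $g>0$ on $[2t_l,4t_l]$ for large $l$.

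Let $t_l'$ be the first zero of $g$ after $2t_l$. Then $t_l'\ge4t_l$, and $t_l'\to0$, since the positive zeros of $g$ accumulate at $0$. We blow up again, at dyadic scales $r_l'$ such that $t_l'/r_l'\to a'>0$. The new profile has $G(a')=0$ and $\nu=0$ on $(a'/2,a')$. This contradicts (b).

Thus $\Sigma(u)$ does not accumulate in $\Lambda_+$. Finally, let $x_0\in\Lambda_+$. If $D^2u(x_0)$ has rank two, then $x_0$ is isolated in $\Lambda$. Otherwise, near $x_0$, the set $\Lambda$ lies on a $C^1$ curve, and all its points other than $x_0$ are regular. On each side of $x_0$, the set $\Lambda$ is then open and closed in the curve. So on each side it is either empty or an analytic arc ending at $x_0$.\qed

\appendix
\section{$\eps$-regularity: proof of Proposition \ref{p:eps}}\label{a:eps}

\emph{Step 1: one improvement.} There are $\eps_1>0$ and $C_1$ such that, under the hypotheses of the proposition with $\eps=\eps_1$, there is a model $\tilde U$ on $B_{2\rho}$ with
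\[
|\tilde U^\pm-U^\pm|\le C_1\delta\ \text{ in }\BB_{4\rho},\qquad\rho^{-n/2}\|u-\tilde U\|_{L^2(B_{2\rho})}\le\rho^{9/2}\delta.
\]
Otherwise, counterexamples with $\eps_1\to0$ would form a flat sequence with $\inf\theta_j/\delta_j\to\infty$. By \eqref{e:energy}, $\int_{B_R}u_j\,d\sigma_j=o(\delta_j)$ for all $R<1$, so $w=0$ on $\Pi\cap B_1$. Lemma \ref{l:correct}, with $p=0$ and $r=1$, then gives a contradiction.

\emph{Step 2: iteration.} Let $\eps\ll\eps_1$. By Vitali's theorem, $U^\pm$ are as close to $q$ in $\BB_{3/2}$ as we wish. Fix $x'\in B'_{1/4}$ and set $r_j=\rho^j/2$. We construct models $U_j$ on $B_{r_j}(x_j)$, where $U_0=U$ and $x_j=(x',\psi_j(x'))$, such that
\begin{equation}\label{e:iterate}
r_j^{-n/2}\|u-U_j\|_{L^2(B_{r_j}(x_j))}\le\delta'r_j^{9/2},\qquad|U^\pm_{j+1}-U_j^\pm|\le C_1\delta'r_j^{9/2}\ \text{ in }\BB_{4r_{j+1}}(x_j),
\end{equation}
with $\delta'=2^{(n+9)/2}\delta$. Suppose that $U_0,\dots,U_j$ have been constructed. Cauchy's estimates give $|x_{i+1}-x_i|\le C\delta r_i^{7/2}$ for $i<j$. They also give, in $\BB_{2r_j}(x_j)$,
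\[
|D^l(U_j^\pm-U^\pm)|\le C\delta\quad\text{for }l\le4,\qquad|D^5U_j^\pm|\le Cr_j^{-1/2}.
\]
In particular, $\theta_j\ge\delta/(2\eps)$ in $B'_{r_j}(x')$. Since $U_j$ and $\nabla U_j$ vanish at $x_j$, the rescalings of $U_j^\pm$ and $u$ by $r_j$ around $x_j$ are close to $q$. After this rescaling, the distance from $u$ to the model is at most $\delta'r_j^{5/2}$, and the density is at least $r_j\delta/(2\eps)$. So Step 1 applies and produces $U_{j+1}$.

\emph{Step 3: regularity from each side.} Let $\bar x=\lim x_j$. By Step 2, $u_{\bar x,r}$ is uniformly close to $q$ in $B_1$ for every $r\le1/4$. Hence $\bar x\in\Lambda$, and $\Lambda\cap B_{1/4}(\bar x)$ lies in the cone $\{|y_n-\bar x_n|\le|y'-x'|/10\}$. As $x'$ is arbitrary, $\Lambda\cap B_{1/4}$ is a Lipschitz graph.

Let $x=\bar x\pm de_n\in B_{1/6}$, with $d$ small, and choose $j$ with $r_{j+1}<4d\le r_j$. In $B_{d/2}(x)$ we have $U_j=U_j^\pm$, and $u-U_j$ is biharmonic. By \eqref{e:iterate}, $|D^5u(x)|\le Cd^{-1/2}$. Thus $u$ is $C^{4,1/2}$ up to $\Lambda$ from each side. Since $u\in W^{3,2}_{loc}$, it is $C^2$ across $\Lambda$, and $D^2u$ is close to $D^2q$ on $\Lambda$. In particular, these points belong to $\Lambda_+$.

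\emph{Step 4: analyticity.} We use the hodograph method of Kinderlehrer, Nirenberg and Spruck \cite{KNS}. Near a point of $\Lambda$, let
\[
y=(x',\partial_nu(x)),\qquad u^*(y)=x_ny_n-u(x).
\]
Then $\Lambda$ corresponds to $\{y_n=0\}$, and $x_n=\partial_nu^*$. The function $u^*$ is $C^2$, vanishes on $\{y_n=0\}$, and is $C^{4,1/2}$ from each side. Off this hyperplane, it solves an analytic quasilinear equation of fourth order. The principal coefficients depend only on $D^2u^*$, and they are close to those of $\Delta^2$. The functions $v^\pm(y)=u^*(y',\pm y_n)$ therefore solve an elliptic system in $\{y_n>0\}$, with the boundary conditions
\[
v^+=v^-=0,\qquad\partial_nv^++\partial_nv^-=0,\qquad\partial_n^2v^+=\partial_n^2v^-.
\]
These conditions are complementing for $\Delta^2$. Indeed, the bounded exponential solutions vanishing at $y_n=0$ are $c^\pm y_ne^{i\xi\cdot y'-|\xi|y_n}$, and the last two conditions give $c^++c^-=0$ and $c^+=c^-$. The complementing condition is stable under small perturbations of the coefficients.

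By Morrey's theorem \cite[Sections 6.7--6.8]{Mor}, classical solutions of nonlinear analytic elliptic systems with analytic complementing boundary conditions are analytic up to the boundary. Hence $v^\pm$ are analytic up to $\{y_n=0\}$. So $\Lambda$ is the graph of the analytic function $\partial_nu^*(\cdot,0)$, and $u$ is analytic up to it from each side.\qed

\end{document}
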